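# Locally decodable codes of quasipolynomial length with O(log log k) queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct binary linear codes that encode $k$ bits into $k^{O(\log k\log\log k)}$ bits, so that every message bit is the XOR of $O(\log\log k)$ codeword bits, each read at a uniformly distributed position. This gives information-theoretic private information retrieval with $O(\log\log k)$ servers and $\tilde O(\log^2 k)$ communication. To our knowledge, all previous constructions with quasipolynomial length, or polylogarithmic communication, use $\Omega(\log k/\log\log k)$ queries, a bound dating from 1990. A variant with $O(\log\log k\cdot\log\log\log k)$ queries corrects any fixed fraction $\delta<1/4$ of errors.

For every $q\ge3$ we also obtain $q$-query codes of length $\exp((\log k)^{O(1+(\log\log k)/q)})$. This answers a question of Ball, Podolskii and Prior, on whose degree-reduction technique we build.

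## 1. Introduction

Logarithms are to base 2. Throughout, $k$ is the message length, $n$ is the block length, and $h=\lceil\log k\rceil$.

A code is a **$(q,\delta,\varepsilon)$-locally decodable code** (LDC) if each message bit can be recovered with probability at least $1/2+\varepsilon$ by reading at most $q$ positions of any word within distance $\delta n$ of the codeword.

We call a code **$q$-smooth** if each message bit can be recovered with certainty from the uncorrupted codeword by $q$ nonadaptive queries, each uniformly distributed over the $n$ positions. With $\delta n$ errors, such a decoder fails with probability at most $q\delta$. Sending each query to a different server gives a perfectly private $q$-server **private information retrieval** (PIR) protocol with queries of $\lceil\log n\rceil$ bits.

The central problem in the area is the trade-off between $q$ and $n$.

### 1.1 Previous results

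**Lower bounds.** Binary two-query LDCs have exponential length [KdW04]. For constant $q\ge3$, the best bound is $k\le\tilde O(n^{1-2/q})$. Following Katz and Trevisan [KT00], it was proved for even $q$ in [KdW04] and for $q=3$ in [AGKM23]. Basu, Hsieh, Kothari and Lin [BHKL24] and Janzer and Manohar [JM25] proved it for all odd $q$.

**Reed–Muller codes.** Polynomial interpolation gives quasipolynomial length, meaning $\log n=(\log k)^{O(1)}$, with $q=\Theta(\log k/\log\log k)$ queries [BFKR97, CGKS98]. With $O(\log\log k)$ queries it gives only $\log n=k^{\Theta(1/\log\log k)}$.

**Matching vector codes.** For constant $q\ge 3$ these give $\log n\le\exp((\log k)^{c_q+o(1)})$, where $c_q>0$ tends to zero as $q$ grows [Yek08, Efr12, DGY11]. For PIR, see also [DG16, GKS25, GR26].

**The Ball–Podolskii–Prior codes.** Very recently, Ball, Podolskii and Prior [BPP26] obtained three-query binary LDCs with $\log n\le(\log k)^{O(\log\log k)}$. For binary linear codes their bound is $(\log k)^{O((\log\log k)^2)}$. They ask whether more queries or servers can improve their bounds.

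To our knowledge, none of these constructions reaches quasipolynomial length with $o(\log k/\log\log k)$ queries.

### 1.2 New results

Our main theorem reduces that number of queries exponentially.

**Theorem 1.** For every $k\ge2$ there is a binary linear $q$-smooth code with
$$q\le 6\log(h+1)=O(\log\log k),\qquad n\le q\,2^{q(h^2+h)}=k^{O(\log k\log\log k)}.$$
The decoder runs in time $\mathrm{poly}(\log k)$ and outputs the XOR of the bits it reads.

Consequently there is a perfectly private PIR protocol with $O(\log\log k)$ servers, one-bit answers, and total communication $O(\log^2k\,(\log\log k)^2)$. In the language of [BFKR97], every Boolean function on $h$ bits has a polynomial-time locally random reduction with $O(\log h)$ queries, in place of $O(h/\log h)$.

A constant fraction of errors costs little more.

**Theorem 2.** For every fixed $\delta<1/4$ there are binary linear $(q,\delta,1/4)$-LDCs with
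$$q=O(\log\log k\cdot\log\log\log k),\qquad n=k^{O(\log k\log\log k)}.$$

We also interpolate between [BPP26] and Theorem 1.

**Theorem 3.** There is an absolute constant $C$ with the following property. For all $q\ge3$ and $k\ge4$, put
$$\ell=(\log k)^{C(1+(\log\log k)/q)}.$$

- (a) There is a perfectly correct and perfectly private $q$-server PIR protocol with $\ell$-bit queries and answers from an alphabet of size $4q$.
- (b) There is a binary $(q,2^{-Cq},2^{-Cq})$-LDC of length at most $2^\ell$.

Thus, for each $\varepsilon>0$, a constant number of queries gives $\log n\le(\log k)^{\varepsilon\log\log k}$ for large $k$. Any number of servers tending to infinity gives queries of length $(\log k)^{o(\log\log k)}$.

### 1.3 Method and credit

View the message as a polynomial $f$ on $\{0,1\}^h$, and the wanted bit as $f(x)$.

The key idea of [BPP26] is to give a server the masked point $u=x\oplus\alpha$, together with masked products of the bits of $u$ and the hidden random bits. The server can then compute a value that differs from $f(x)$ by a polynomial in $x$ whose degree is smaller by a constant factor. They repeat this $O(\log h)$ times with the same server. The masks of each round must stay hidden in later rounds, so the query length is multiplied by $\mathrm{poly}(h)$ each time.

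We add two ideas.

1. **Restart with fresh servers.** The randomness of a round is independent of $x$, so all later servers may receive it in the clear. For them, the remainder is a known polynomial of lower degree. The costs of the rounds now add instead of multiplying. Recursion over servers has a long history in PIR, going back to Ambainis [Amb97].

2. **A round from an error-correcting code.** After a restart, the terms of $f(u+\alpha)$ with high degree in $u$ have low degree in $\alpha$. An ordinary binary code can handle these terms. The resulting round works over $\mathbb F_2$, costs $h^2+h$ bits, and applies all the way down to degree zero.

Sections 2 and 3 prove Theorem 1. Sections 4 and 5 prove Theorems 2 and 3. No result of [BPP26] is used without proof.

## 2. Schemes and restarting

For a vector $w$ and a set $I$ of coordinates, write $w_I=\prod_{i\in I}w_i$, with $w_\varnothing=1$. Write $w|_I$ for the restriction of $w$ to $I$.

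Let $K$ be a finite field. Every function $\{0,1\}^h\to K$ is given by a unique multilinear polynomial. Let $\mathcal P_D$ be the space of those of degree at most $D$. In particular, $\mathcal P_h$ contains all functions.

**Definition.** A **$(q,\ell)$-scheme** for $\mathcal P_D$ consists of:

- sets $\Omega_1,\dots,\Omega_q$, each of size at most $2^\ell$;
- linear maps $f\mapsto A_j^f$ from $\mathcal P_D$ to tables $A_j^f:\Omega_j\to K$;
- for each $x\in\{0,1\}^h$, a random tuple $(\tau_1,\dots,\tau_q)$, chosen without reference to $f$.

We require that each $\tau_j$ is uniform in $\Omega_j$, and that for all $f\in\mathcal P_D$ we always have
$$f(x)=\sum_{j=1}^qA_j^f(\tau_j).$$

**Definition.** A **reduction from degree $D$ to degree $D'$ of cost $c$** consists of:

- a set $\Omega$ of size at most $2^c$;
- for each $x\in\{0,1\}^h$, a bijection $\rho\mapsto\tau(x,\rho)$ of $\Omega$;
- a linear map $f\mapsto A^f$ from $\mathcal P_D$ to tables $A^f:\Omega\to K$.

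We require that for every $f\in\mathcal P_D$ and every fixed $\rho$, the function
$$f_\rho(x)=f(x)-A^f(\tau(x,\rho))$$
belongs to $\mathcal P_{D'}$.

**Lemma 4 (restarting).** A reduction from $D$ to $D'$ of cost $c$, together with a $(q,\ell)$-scheme for $\mathcal P_{D'}$, gives a $(q+1,\ell+c)$-scheme for $\mathcal P_D$.

*Proof.* Given $x$, choose $\rho\in\Omega$ uniformly. Independently choose the queries $\tau_1,\dots,\tau_q$ of the given scheme for $x$. The new queries are
$$\tau(x,\rho),\quad(\rho,\tau_1),\ \dots,\ (\rho,\tau_q).$$
The first is uniform because $\tau(x,\cdot)$ is a bijection. The others are uniform by independence.

Define the corresponding answers to be
$$A^f(\tau(x,\rho)),\quad A_1^{f_\rho}(\tau_1),\ \dots,\ A_q^{f_\rho}(\tau_q).$$
Each answer depends only on $f$ and its own query, and is linear in $f$. Their sum is $A^f(\tau(x,\rho))+f_\rho(x)=f(x)$. ∎

## 3. One query removes a ninth of the degree

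In this section $K=\mathbb F_2$. The random string is a pair
$$\rho=(\alpha,B)\in\Omega=\mathbb F_2^h\times\mathbb F_2^{h\times h}.$$
The query is $\tau(x,\rho)=(u,Y)$, where
$$u=x+\alpha,\qquad Y=B+u\alpha^{\mathsf T}.\tag{1}$$
For fixed $x$ this is a bijection of $\Omega$: recover $\alpha$ from $u$, and then $B$ from $Y$.

The next lemma shows how to compute a monomial $u_S\alpha_T$ from $(u,Y)$, up to terms of much lower degree in $u$.

**Lemma 5.** Let $r\ge0$ be an integer, and let $S,T\subseteq[h]$ satisfy $|S|\ge8r$ and $|T|\le r$. There is a function $A_{S,T}:\Omega\to\mathbb F_2$ such that, for every fixed $(\alpha,B)$, the function
$$u\longmapsto A_{S,T}(u,B+u\alpha^{\mathsf T})-u_S\alpha_T$$
has degree at most $|S|-r-1$.

*Proof.* **Choosing a code.** There is a matrix $G\in\mathbb F_2^{S\times T}$ such that $Ga$ has Hamming weight at least $2r+1$ for every nonzero $a\in\mathbb F_2^T$.

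This is vacuous if $T=\varnothing$. Otherwise $r\ge1$, and we choose $G$ uniformly. For fixed $a\ne0$, the vector $Ga$ is uniform. Hoeffding's inequality, applied to $8r$ of its coordinates, shows that its weight is at most $2r$ with probability at most $e^{-r}$. Since $2^re^{-r}<1$, a suitable $G$ exists.

Let $\Phi:\mathbb F_2^S\to\mathbb F_2$ be the indicator of the Hamming ball of radius $r$ around $G\mathbf 1$. The balls of radius $r$ around the codewords $Ga$ are disjoint. Hence
$$\Phi(w)=\prod_{j\in T}a_j\qquad\text{whenever }\operatorname{dist}(w,Ga)\le r.\tag{2}$$
Write $\Phi(w)=\sum_{I\subseteq S}\phi_Iw_I$.

**The function.** For $i\in S$ put $v_i=\sum_{j\in T}G_{ij}Y_{ij}$, and define
$$A_{S,T}(u,Y)=\sum_{I\subseteq S}\phi_I\,v_I\,u_{S\setminus I}.$$

**Its expansion.** Fix $(\alpha,B)$, and put $c=G(\alpha|_T)$ and $b_i=\sum_{j\in T}G_{ij}B_{ij}$. Neither $b$ nor $c$ depends on $u$. When $Y=B+u\alpha^{\mathsf T}$, we have $v_i=b_i+c_iu_i$. Expanding the products gives
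$$A_{S,T}(u,B+u\alpha^{\mathsf T})=\sum_{J\subseteq S}\Delta_J\,b_J\,u_{S\setminus J},
\qquad \Delta_J=\sum_{I:\,J\subseteq I\subseteq S}\phi_I\,c_{I\setminus J}.\tag{3}$$

Consider the subcube through $c$ whose free coordinates are $J$. Over $\mathbb F_2$, the sum of $w_I$ over this subcube is $c_{I\setminus J}$ if $J\subseteq I$, and zero otherwise. Therefore
$$\Delta_J=\sum_{J'\subseteq J}\Phi(c+\mathbf 1_{J'}).$$

If $|J|\le r$, every summand equals $\alpha_T$ by (2). Thus $\Delta_\varnothing=\alpha_T$, and $\Delta_J=0$ for $1\le|J|\le r$. So (3) equals $u_S\alpha_T$ plus terms with $|J|\ge r+1$. Those terms have degree at most $|S|-r-1$ in $u$. ∎

The simplest instance of this cancellation uses the repetition code. If $v_i=b_i+au_i$ for a bit $a$, then
$$v_1v_2u_3+v_1v_3u_2+v_2v_3u_1=a\,u_1u_2u_3+(b_1b_2u_3+b_1b_3u_2+b_2b_3u_1).$$
All terms quadratic in $u$ have cancelled.

**Lemma 6.** Over $\mathbb F_2$, for every $D\ge1$ there is a reduction from degree $D$ to degree $D-\lfloor D/9\rfloor-1$ of cost $h^2+h$.

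*Proof.* Use the query (1), and put $r=\lfloor D/9\rfloor$. If $f(x)=\sum_{|U|\le D}a_Ux_U$, then
$$f(u+\alpha)=\sum_{\substack{S\cap T=\varnothing\\|S|+|T|\le D}}a_{S\cup T}\,u_S\alpha_T.$$
Call a pair $(S,T)$ in this sum *high* if $|S|\ge D-r$. A high pair has $|S|\ge8r$ and $|T|\le r$, so we may define
$$A^f=\sum_{(S,T)\text{ high}}a_{S\cup T}\,A_{S,T}.$$
This is linear in $f$.

Fix $(\alpha,B)$, and consider $f(u+\alpha)-A^f(u,B+u\alpha^{\mathsf T})$ as a function of $u$. Each high pair contributes degree at most $D-r-1$, by Lemma 5. Every other pair has $|S|\le D-r-1$. Substituting $u=x+\alpha$ does not increase the degree, so $f_\rho\in\mathcal P_{D-r-1}$. ∎

**Theorem 7.** Over $\mathbb F_2$, for every $d\ge1$ the space $\mathcal P_d$ has a $(q,(q-1)(h^2+h))$-scheme with $q\le6\log(d+1)$.

*Proof.* Set $D_0=d$ and $D_{i+1}=D_i-\lfloor D_i/9\rfloor-1$, stopping at the first $j$ with $D_j=0$. Since $\lfloor D/9\rfloor\ge(D-8)/9$, we have $D_{i+1}+1\le\frac89(D_i+1)$. Hence
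$$2\le D_{j-1}+1\le(8/9)^{j-1}(d+1).$$
As $(9/8)^6>2$, this gives $j-1\le6(\log(d+1)-1)$.

The constants $\mathcal P_0$ have a $(1,0)$-scheme, whose table has one entry. Applying Lemmas 4 and 6 a total of $j$ times gives the required scheme with $q=j+1$. ∎

For comparison, more than $d$ servers are necessary if the coordinates of $x$ are secret-shared independently and the answers are added [BIW10]. The products in (1) take us outside that model.

**Proof of Theorem 1.** Pad the message with zeros and regard it as a function $f:\{0,1\}^h\to\mathbb F_2$. Apply Theorem 7 with $d=h$.

All table sizes are powers of two. Repeat the smaller tables until all $q$ have the same size, and concatenate them. This is a linear code of length at most $q2^{q(h^2+h)}$.

To decode $f(x)$, generate the scheme's queries, choose a uniformly random copy of each requested entry, and read the entries in random order. Each query is then uniform over the codeword, and the XOR of the answers is $f(x)$. Generating the queries requires only $q-1$ evaluations of (1). ∎

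## 4. A constant fraction of errors

We use a standard sampling argument, in the spirit of Alon, Edmonds and Luby [AEL95], followed by the Hadamard code.

**Proof of Theorem 2.** Start with the code of Theorem 1. Add all-zero tables to make the number $q_0$ of queries a power of two. This at most doubles the number of queries. The length $n_0$ is now a power of two, so we identify the positions with a field $F$.

Put $\varepsilon=(1/4-\delta)/2$ and $t=\lceil2q_0/\varepsilon^2\rceil$. For large $k$ we can fix $Z\subseteq F$ of size $t$. Re-encode a codeword $c:F\to\mathbb F_2$ as
$$c'(a,b,v)=\sum_{z\in Z}v_z\,c(a+bz),\qquad a,b\in F,\quad v\in\mathbb F_2^Z.$$
The new code is linear and has length $n_0^2\,2^t=k^{O(\log k\log\log k)}$.

Fix a word with at most a $\delta$ fraction of errors. Let $\eta(a,b)$ be its error fraction in block $(a,b)$, and define
$$\varphi_z(i)=\mathbb E[\eta(a,b)\mid a+bz=i]-\mathbb E\eta,\qquad
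\varphi(i)=\frac1t\sum_{z\in Z}\varphi_z(i).$$

For uniform $(a,b)$, the variables $a+bz$ are pairwise independent. So the functions $\varphi_z(a+bz)$ are the projections of $\eta-\mathbb E\eta$ onto mutually orthogonal subspaces. By convexity and Bessel's inequality,
$$\mathbb E_i\,\varphi(i)^2\le\frac1t\sum_z\mathbb E_i\,\varphi_z(i)^2\le\frac{\operatorname{Var}\eta}{t}\le\frac1{4t}.$$
Call $i$ *bad* if $\varphi(i)>\varepsilon$. The fraction of bad positions is at most $1/(4t\varepsilon^2)\le1/(8q_0)$.

To estimate $c(i)$, choose $z\in Z$ uniformly, then $(a,b)$ uniformly subject to $a+bz=i$, and then $v$ uniformly. Add the received bits at $(a,b,v)$ and $(a,b,v+e_z)$. If $i$ is not bad, the result is wrong with probability at most
$$2(\delta+\varepsilon)=\tfrac12-2\varepsilon.$$
The majority of $O(\varepsilon^{-2}\log q_0)$ independent estimates is then wrong with probability at most $1/(8q_0)$.

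Run the smooth decoder, answering each of its queries by this procedure. Each of its $q_0$ queries is uniform, so the total failure probability is at most $1/8+1/8$. The number of bits read is $O(\varepsilon^{-2}q_0\log q_0)$. ∎

## 5. Every number of queries

With fewer servers, each server must perform several rounds before we restart. We use the odd-characteristic round of [BPP26] for this purpose.

We need its parameters to depend on the current degree rather than on $h$, so we give a complete proof. Lemmas 8 and 9 are versions of their flat-extension and correlation lemmas. The proof of Lemma 9 follows their argument, which adapts a construction of Sherstov [She13]. Lemmas 10 and 11 adapt their reduction phase.

### 5.1 Two algebraic tools

**Lemma 8.** For all $m,r\ge0$ there is $P\in\mathbb Z[X_1,\dots,X_m]$ of degree at most $m+2r$ with the following property. For every $\gamma\in\{0,1\}^m$, all monomials in $W$ of $P(\gamma+W)-\gamma_1\cdots\gamma_m$ have degree greater than $r$.

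*Proof.* Let $g(t)=\sum_{i\ge1}\frac12\binom{2i}{i}t^i\in\mathbb Z[[t]]$, so that $(1+2g(t))^2=(1-4t)^{-1}$.

Put $t=X(1-X)$, so that $1-4t=(2X-1)^2$. As a power series around $X=a\in\{0,1\}$, the expression $(2X-1)(1+2g(t))$ has square $1$ and constant term $2a-1$. It therefore equals $2a-1$. Equivalently,
$$X+(2X-1)g(t)=a.$$

Expand $\prod_j\bigl(X_j+(2X_j-1)g(t_j)\bigr)$ with the $t_j$ as independent variables. Delete the terms of total degree greater than $r$ in the $t_j$, and substitute $t_j=X_j(1-X_j)$. The result $P$ has degree at most $m+2r$. Every deleted term vanishes to order greater than $r$ at every Boolean point, which proves the claim. ∎

**Lemma 9.** Let $b,r,E$ be integers with $0\le r\le b/200$ and $2\le E\le2^{b/20-1}$. There are an integer linear form $z(w)=\sum_{i=1}^{2b}\theta_iw_i$ and weights $\mu:\{0,1\}^{2b}\to\mathbb Q$ such that
$$\sum_w\mu(w)z(w)^E=1,\qquad \sum_w\mu(w)z(w)^eQ(w)=0\tag{4}$$
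whenever $0\le e<E-r$ and $\deg Q\le r$.

Moreover, for every $h$ there is an odd prime $p\le2^{O(h)}$ such that these weights reduce modulo $p$ for all admissible $(b,r,E)$ with $b\le h$.

*Proof.* Choose a prime $M$ with $E<M\le2E$. Then $M$ is odd and $M\le2^{b/20}$. For $\omega\in\{0,\dots,M-1\}^b$ and $0\le a<M$, let
$$F_a=\{X\in\{0,1\}^b:\ \omega\cdot X\equiv a\pmod M\}.$$

**Step 1: weights on each $F_a$.** Write $\chi_I(X)=(-1)^{\sum_{i\in I}X_i}$, and consider the integer Gram matrix
$$\Gamma_a(I,J)=\sum_{X\in F_a}\chi_I(X)\chi_J(X),\qquad |I|,|J|\le r.$$
It has at most $2^{b/20}$ rows, since the binary entropy of $1/200$ is less than $1/20$.

Expand the indicator of $F_a$ in additive characters modulo $M$. The trivial character contributes the identity matrix to $M2^{-b}\Gamma_a$. The other characters change each entry by at most
$$\eta=\sum_{j=1}^{M-1}\prod_{i=1}^b\max\bigl(|\cos(\pi j\omega_i/M)|,\ |\sin(\pi j\omega_i/M)|\bigr).$$

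Choose $\omega$ uniformly. The square of each factor is $(1+|\cos(2\pi j\omega_i/M)|)/2$, and the mean of $\cos^2(2\pi j\omega_i/M)$ is $1/2$. So each factor has mean at most
$$\sqrt{(1+2^{-1/2})/2}<2^{-1/10}.$$
We can therefore fix $\omega$ with $\eta<M2^{-b/10}\le2^{-b/20}$. Each $M2^{-b}\Gamma_a$ then differs from the identity by a matrix of norm less than one, so each $\Gamma_a$ is invertible.

Solving a linear system with matrix $\Gamma_a$ gives rational weights $\lambda_a$ on $F_a$ for which $\sum_X\lambda_a(X)\chi_I(X)$ is $1$ when $I=\varnothing$, and $0$ when $1\le|I|\le r$. Hence
$$\sum_{X\in F_a}\lambda_a(X)Q(X)=\mathbb E_{X\in\{0,1\}^b}Q(X)\qquad\text{for }\deg Q\le r.\tag{5}$$

**Step 2: weights on integer level sets.** Write $w=(X,X')$ and put $z(w)=\omega\cdot X-M|X'|$, where $|X'|$ is the Hamming weight.

For $X\in F_a$, the number $t=(\omega\cdot X-a)/M$ is an integer between $0$ and $b$. Spread the weight $\lambda_a(X)$ equally over the pairs $(X,X')$ with $|X'|=t$. This defines weights $\nu_a$ of total mass one, supported on $\{z=a\}$.

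For $|I|+|J|\le r$,
$$\sum_{X,X'}\nu_a(X,X')\,X_IX'_J=\binom b{|J|}^{-1}\sum_{X\in F_a}\lambda_a(X)\,X_I\binom{(\omega\cdot X-a)/M}{|J|}.$$
The expression multiplying $\lambda_a(X)$ is a polynomial of total degree at most $r$ in $(X,a)$. By (5), the sum is a polynomial of degree at most $r$ in $a$. By linearity, the same holds for $\sum_w\nu_a(w)Q(w)$ whenever $\deg Q\le r$.

**Step 3: a finite difference.** Define
$$\mu=\frac1{E!}\sum_{a=0}^E(-1)^{E-a}\binom Ea\nu_a.$$
The $E$-th finite difference sends $a^E$ to $E!$ and annihilates polynomials of degree less than $E$. This proves (4).

**The prime.** A prime dividing a denominator of $\mu$ divides $E!$, $b!$, or some $\det\Gamma_a$. Hadamard's inequality gives $1\le\det\Gamma_a\le2^{b2^b}$, so each determinant has at most $b2^b$ prime factors. Over all admissible parameters with $b\le h$, only $2^{O(h)}$ primes are excluded. Some odd prime $p\le2^{O(h)}$ remains. ∎

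For the rest of this section, fix this prime, let $K=\mathbb F_p$, and assume $h\ge2$.

### 5.2 Several rounds with one server

**Lemma 10.** Let $s\le h$ and $m$ be nonnegative integers. Put $b=\lfloor s/4\rfloor$, $r=\lfloor s/800\rfloor$ and $E=m+2r$, and suppose $2\le E\le2^{b/20-1}$.

Let $F(u,\gamma)$ be a multilinear polynomial of degree at most $s$ in $u\in\{0,1\}^h$ and at most $m$ in $\gamma\in\{0,1\}^N$. Then there is a function $A$ such that, for all Boolean $u,\gamma$ and all $B\in K^{h\times N}$,
$$F(u,\gamma)=A(u,B+u\gamma^{\mathsf T})+F'(u,\gamma,B).$$
Here $F'$ is a polynomial of degree at most $s-r-1$ in $u$ and at most $E$ in $(\gamma,B)$. Both $A$ and $F'$ can be chosen linearly in $F$.

*Proof.* Call a function *negligible* if it is given by a polynomial obeying the degree bounds for $F'$. It suffices to treat each monomial $u_S\gamma_T$ and extend linearly. We use induction on $|S|$. If $|S|\le s-r-1$, the monomial is itself negligible.

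Otherwise $|S|\ge s-r\ge2b$. Choose $S'\subseteq S$ of size $2b$, and put $w=u|_{S'}$ and $\chi(w)=(-1)^{|w|}$. Take $z$ and $\mu$ from Lemma 9 on these coordinates.

By Möbius inversion, the coefficient of $w_I$ in the multilinear expansion of $\chi\mu z^e$ is
$$(-1)^{|I|}\sum_w\mu(w)z(w)^e\prod_{i\in S'\setminus I}(1-w_i).$$
So (4) has two consequences:

- (i) $\chi\mu z^E$ equals $w_{S'}$ plus terms of lower degree.
- (ii) $\chi\mu z^e$ has degree at most $2b-r-1$ whenever $e<E-r$.

Take $P$ from Lemma 8 in the variables indexed by $T$. Its degree is at most $E$, so $\widetilde P(z,y)=z^EP(y/z)$ is a polynomial. For $j\in T$ put $y_j=\sum_{i\in S'}\theta_iY_{ij}$, and define
$$A_0(u,Y)=u_{S\setminus S'}\,\chi(w)\mu(w)\,\widetilde P(z(w),y).$$

When $Y=B+u\gamma^{\mathsf T}$, we have $y=z\,\gamma|_T+\beta$, where $\beta$ is linear in $B$ and does not depend on $u$. Let $P_t(\gamma,\beta)$ be the part of $P(\gamma|_T+\beta)$ of degree $t$ in $\beta$. Its total degree is at most $E$. For Boolean $\gamma$, Lemma 8 gives
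$$\widetilde P(z,y)=z^E\gamma_T+\sum_{t=r+1}^Ez^{E-t}P_t(\gamma,\beta).$$

By (ii), the sum over $t$ contributes a negligible function to $A_0$. By (i), the first term contributes $u_S\gamma_T$ plus a fixed linear combination of monomials $u_{S''}\gamma_T$ with $|S''|<|S|$. The induction hypothesis handles those monomials. ∎

**Lemma 11.** For integers $1\le D\le h$ and $L\ge1$, there is a reduction over $\mathbb F_p$ of cost $h^{O(L)}$ from degree $D$ to some degree $D'\le D$ satisfying
$$D'\le\max\{D2^{-L},\ 100\log(6D)\}.$$

*Proof.* Choose $\alpha\in\{0,1\}^h$ uniformly and put $u=x\oplus\alpha$. Since $x_i=u_i+\alpha_i-2u_i\alpha_i$, the function $f(u\oplus\alpha)$ has degree at most $D$ in each of $u$ and $\alpha$. Start with $\gamma=\alpha$ and $s=m=D$.

In each round, choose a fresh uniform matrix $B$, append $Y=B+u\gamma^{\mathsf T}$ to the query, and apply Lemma 10. Then append the binary digits of the entries of $B$ to $\gamma$. Each entry of $B$ is linear in its digits, so the remainder is again a polynomial in $u$ and Boolean hidden variables. The degree bounds become
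$$s\leftarrow s-r-1,\qquad m\leftarrow m+2r.$$
Stop after $800L$ rounds, or earlier if $s<100\log(6D)$.

We check the hypothesis of Lemma 10. The quantity $m+2s$ never increases, so $D\le E\le3D$ in every round. When a round is performed, $D\ge s\ge100\log(6D)$. Thus $E\ge2$ and $b\ge20\log(6D)$, which gives $E\le2^{b/20-1}$.

Each round multiplies $s$ by at most $1-1/800$, so the final value of $s$ satisfies the claimed bound. For fixed randomness, each $u_i$ is $x_i$ or $1-x_i$. The final remainder therefore has degree at most $s$ in $x$.

The query consists of $u$ and all the matrices $Y$. The table entry is the sum of the functions $A$ from all rounds, and is linear in $f$. For fixed $x$, the map from randomness to query is a bijection: recover $\alpha$ first, and then the matrices $B$ in order.

Each round multiplies the length of $\gamma$ by $1+h\lceil\log p\rceil=h^{O(1)}$. The total cost is $h^{O(L)}$. ∎

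### 5.3 Proof of Theorem 3

If $q\ge6\log(h+1)$, both parts follow from Theorem 1. Assume otherwise, and put
$$L=\left\lceil\frac{\log h}{q-2}\right\rceil=O\Bigl(1+\frac{\log h}{q}\Bigr).$$

Starting from degree $h$, apply Lemma 11 a total of $q-2$ times. We claim that the final degree $D_*$ is $O(L)$.

If every application divides the degree by at least $2^L$, then $D_*\le1$. Otherwise, some application starts at a degree $D$ with $D\le2^L\cdot100\log(6D)$. This forces $\log(6D)=O(L)$, so that application ends at degree $O(L)$. Later applications do not increase the degree, which proves the claim.

The space $\mathcal P_{D_*}$ has the usual two-query Hadamard scheme. Write $f(x)=\langle a_f,v(x)\rangle$, where $v(x)$ lists the monomials of degree at most $D_*$. Choose a uniform vector $w$, query $w$ and $v(x)-w$, and answer each query by its inner product with $a_f$. The query length is at most $(h+1)^{D_*}\log p=h^{O(L)}$.

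Lemma 4 now gives a $(q,h^{O(L)})$-scheme for all functions $\{0,1\}^h\to\mathbb F_p$.

For a Boolean message $f$, apply this scheme to $\frac{p-1}2f$. Represent the answers by integers $a_j\in\{0,\dots,p-1\}$. Then
$$\sum_{j=1}^q\frac{a_j}p\equiv\frac{p-1}{2p}\,f(x)\pmod 1,\qquad \frac13\le\frac{p-1}{2p}<\frac12.\tag{6}$$

**Part (a).** Server $j$ returns $\lfloor4qa_j/p\rfloor$. These values locate the left side of (6) in an interval of length $1/4$, which determines $f(x)$. Privacy holds because each query is uniform.

**Part (b).** Put $\vartheta_j=2\pi a_j/p$. By (6), the quantity
$$\cos\Bigl(\sum_j\vartheta_j\Bigr)=\sum_{\substack{J\subseteq[q]\\|J|\text{ even}}}(-1)^{|J|/2}\prod_{j\in J}\sin\vartheta_j\prod_{j\notin J}\cos\vartheta_j$$
equals $1$ if $f(x)=0$, and is at most $-1/2$ if $f(x)=1$.

Replace each table entry $a$ by two blocks of $N_0=q2^{q+1}$ signs. Choose them so that their averages are within $1/N_0$ of $\cos(2\pi a/p)$ and $\sin(2\pi a/p)$ respectively. Repeat the tables so that they have equal sizes, for example the product of their sizes. As $q=O(\log h)$, the total length is still $\exp(h^{O(L)})$.

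The decoder generates the scheme's queries and a uniformly random even-sized set $J\subseteq[q]$. In a random copy of table $j$, it reads a random sign from the sine block of the requested entry if $j\in J$, and from the cosine block otherwise. It multiplies the $q$ signs and $(-1)^{|J|/2}$, and outputs $0$ if the product is positive and $1$ otherwise.

The expectation of this product is within $q/N_0=2^{-q-1}$ of $2^{1-q}\cos(\sum_j\vartheta_j)$. So the decoder is correct with probability at least $1/2+2^{-q-2}$.

Each query is uniform in its own table. A $\delta$ fraction of errors therefore lowers the success probability by at most $q\delta$. Taking $\delta=2^{-q-3}/q$ completes the proof. ∎

## 6. What remains open

We do not obtain quasipolynomial length with a constant number of queries. In Theorem 3, halving the degree uses either a constant number of additional servers or a factor $\mathrm{poly}(\log k)$ in query length, and about $\log\log k$ halvings are needed.

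We also do not obtain polynomial length, since the matrix in (1) already has $\log^2k$ entries. For constant $q$, the bound $k\le\tilde O(n^{1-2/q})$ remains the best known lower bound on the length.

## References

- **[AEL95]** N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
- **[AGKM23]** O. Alrabiah, V. Guruswami, P. Kothari, P. Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. STOC 2023.
- **[Amb97]** A. Ambainis. Upper bound on the communication complexity of private information retrieval. ICALP 1997.
- **[BFKR97]** D. Beaver, J. Feigenbaum, J. Kilian, P. Rogaway. Locally random reductions: improvements and applications. J. Cryptology, 1997. Preliminary version in CRYPTO 1990.
- **[BHKL24]** A. Basu, J.-T. Hsieh, P. Kothari, A. Lin. Improved lower bounds for all odd-query locally decodable codes. arXiv:2411.14361.
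- **[BIW10]** O. Barkol, Y. Ishai, E. Weinreb. On $d$-multiplicative secret sharing. J. Cryptology, 2010.
- **[BPP26]** M. Ball, V. Podolskii, M. Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483.
- **[CGKS98]** B. Chor, O. Goldreich, E. Kushilevitz, M. Sudan. Private information retrieval. J. ACM, 1998.
- **[DG16]** Z. Dvir, S. Gopi. 2-server PIR with subpolynomial communication. J. ACM, 2016.
- **[DGY11]** Z. Dvir, P. Gopalan, S. Yekhanin. Matching vector codes. SIAM J. Comput., 2011.
- **[Efr12]** K. Efremenko. 3-query locally decodable codes of subexponential length. SIAM J. Comput., 2012.
- **[GKS25]** F. Ghasemi, S. Kopparty, M. Sudan. Improved PIR schemes using matching vectors and derivatives. STOC 2025.
- **[GR26]** A. Gupte, S. Ragavan. Exponentially fewer-server PIR from sparser $S$-decoding polynomials. arXiv:2607.22033.
- **[JM25]** O. Janzer, P. Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. FOCS 2025.
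- **[KdW04]** I. Kerenidis, R. de Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. J. Comput. Syst. Sci., 2004.
- **[KT00]** J. Katz, L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
- **[She13]** A. Sherstov. Optimal bounds for sign-representing the intersection of two halfspaces by polynomials. Combinatorica, 2013.
- **[Yek08]** S. Yekhanin. Towards 3-query locally decodable codes of subexponential length. J. ACM, 2008.
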